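\documentclass[11pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\abs}[1]{\vert #1 \vert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Metric cotype estimates via local variation for doubling, planar and general metric spaces}
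\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every metric space which threshold-embeds into Hilbert space has metric cotype $2$, with the optimal scaling parameter.
This answers a question of Ding, Lee and Peres, and a question of Naor on doubling spaces and planar graphs.
The main step is to estimate long increments by the local variation of a measure-valued path.
We also show that an arbitrary metric space has metric cotype $q>1$ if and only if the normed spaces that are finitely representable in it have Rademacher cotype $q$ with a uniform constant.
\end{abstract}

\tableofcontents

\section{Introduction}

Metric cotype is a nonlinear counterpart of Rademacher cotype.
Following Mendel and Naor \cite{MN08}, a metric space $(X,d)$ has \emph{metric cotype $q$} with constant $\Gamma$ if for every $n\in\bbN$ there is an even $m$ such that every $f:\bbZ_m^n\to X$ satisfies
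\begin{equation}\label{eq:cotype}
\sum_{j=1}^n \bbE\, d\bigl(f(x+\tfrac m2 e_j),f(x)\bigr)^q \le \Gamma^q m^q\, \bbE\, d\bigl(f(x+\eps),f(x)\bigr)^q .
\end{equation}
Here $x\in\bbZ_m^n$ and $\eps\in\{-1,0,1\}^n$ are independent and uniformly distributed.
We write $\Gamma_q(X)$ for the infimum of such $\Gamma$.
If $X$ has at least two points, then necessarily $m\ge n^{1/q}/\Gamma$, see \cite{MN08}.
One speaks of \emph{sharp} metric cotype if $m=O(n^{1/q})$ is possible.

For Banach spaces, metric and Rademacher cotype coincide, and metric cotype is sharp under the assumption of $K$-convexity \cite{MN08}; see also \cite{GMN11}.
Eskenazis, Mendel and Naor \cite{EMN19} proved sharp metric cotype for spaces with a suitable barycenter map, among them trees and Hadamard spaces.
All these proofs average $f$ inside $X$, and this operation is missing in many basic examples.
Naor \cite[Section 4]{Nao12} asked whether doubling spaces and planar graphs have metric cotype $2$.
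Ding, Lee and Peres \cite{DLP13} proved that these spaces have Markov type $2$, by means of embeddings that control one scale at a time.
They asked whether every space with such an embedding into Hilbert space has metric cotype $2$, and observed that metric cotype $q$ for \emph{some} finite $q$ follows from the nonlinear Maurey--Pisier theorem of \cite{MN08}.
We are not aware of a later answer to either question.

We answer both questions affirmatively.
Our use of local variation is suggested by the work of Friz, Kern and Zorin-Kranich \cite{FKZ24} on Besov estimates for rough differential equations.
They enlarge the state space until the objects of interest are described by a single path, work with the subadditive two-parameter function attached to this path, prove precise estimates for local variation, and apply the outer integral norm only at the end.
We use no theorem of \cite{FKZ24}, but our argument has a similar outline, with the values of $f$ replaced by probability measures on $X$.

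The reason for passing to variation is the following.
An increment of size $\lambda$ is detected only by the embedding at scale $\lambda$.
The $n$ increments on the left-hand side of \eqref{eq:cotype} may have very different sizes, so no single embedding detects them all.
Variation, on the other hand, adds up along a path and can be measured at a much smaller scale.
At each point of the torus we find one such scale that serves all $n$ directions.

\paragraph{Threshold embeddings}
Let $K\ge1$.
We say that $X$ \emph{$K$-threshold-embeds} into a metric space $(Y,d_Y)$ if for every $\lambda>0$ there are $c_\lambda>0$ and a $c_\lambda$-Lipschitz map $\Phi_\lambda:X\to Y$ with
\begin{equation}\label{eq:threshold}
d(y,z)\ge\lambda \quad\Longrightarrow\quad d_Y(\Phi_\lambda(y),\Phi_\lambda(z))\ge c_\lambda\lambda/K .
\end{equation}
If $Y$ is a normed space, we normalize $c_\lambda=1$.

\begin{theorem}[cf.\ Theorem~\ref{thm:threshold}]\label{thm:IntroThreshold}
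If $X$ $K$-threshold-embeds into a Hilbert space, then \eqref{eq:cotype} holds with $q=2$ and $\Gamma\lesssim K$ for every even $m\ge\sqrt n$.
More generally, a space that threshold-embeds into a $K$-convex Banach space of cotype $q$ has sharp metric cotype $q$.
\end{theorem}

Threshold embeddings into Hilbert space exist for weighted planar graphs with an absolute constant $K$, for weighted graphs excluding a fixed minor, for doubling spaces, and for spaces of finite Assouad--Nagata dimension; see \cite{Rao99} and \cite[Section 3.3]{DLP13}.
Thus all of these have sharp metric cotype $2$.

\paragraph{Doubling spaces}
Let $D\ge2$.
A metric space is \emph{$D$-doubling} if each closed ball can be covered by $D$ closed balls of half the radius.
For such spaces, which include the Heisenberg group and the Laakso graphs, we also determine the order of the constant.

\begin{theorem}[cf.\ Theorem~\ref{thm:doubling}]\label{thm:IntroDoubling}
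If $X$ is $D$-doubling, then \eqref{eq:cotype} holds with $q=2$ and $\Gamma\lesssim\sqrt{\log D}$ for every even $m\ge\sqrt{n/\log D}$.
The order $\sqrt{\log D}$ is optimal.
\end{theorem}

\paragraph{General metric spaces}
If no bound on $m$ is required, the same division into a local estimate and an outer norm gives a complete description of metric cotype.
Call a normed space $E$ \emph{finitely representable} in $X$ if every finite subset of $E$ embeds into $X$, up to scaling, with distortion arbitrarily close to $1$.
Let $C_q^*(X)$ be the supremum of the Rademacher cotype $q$ constants of all finite-dimensional $E$ with this property.

\begin{theorem}[cf.\ Theorem~\ref{thm:characterization}]\label{thm:IntroCharacterization}
For every metric space $X$ and every $1<q<\infty$,
\[
\tfrac14\, C_q^*(X)\le\Gamma_q(X)\le\tfrac34\, C_q^*(X).
\]
\end{theorem}

The nonlinear Maurey--Pisier theorem of \cite{MN08} describes when $X$ has some finite metric cotype.
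Theorem~\ref{thm:IntroCharacterization} treats each exponent separately.
It has the following consequences.

\begin{theorem}[cf.\ Section~\ref{sec:applications}]\label{thm:IntroApplications}
Let $1<q<\infty$.
\begin{enumerate}[(i)]
\item A space that threshold-embeds into any metric space of metric cotype $q$ has metric cotype $q$.
\item Metric cotype $q$ implies metric cotype $\tilde q$ for all $\tilde q>q$, and it is preserved by finite unions.
\item Alexandrov spaces of nonnegative curvature have metric cotype $2$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm:IntroCharacterization} uses compactness and gives no bound on $m$.
Sharpness can indeed fail in (iii), see Example~\ref{ex:Wasserstein}.
We do not know whether (i) holds for sharp metric cotype and arbitrary targets.

\subsubsection*{Structure of this paper}

Section~\ref{sec:norms} fixes notation and extends $f$ to a measure-valued map on $\bbR^n$.
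Section~\ref{sec:variation} contains the local variation estimate for paths of measures.
In Section~\ref{sec:sharp}, we apply the outer norm and obtain Theorems~\ref{thm:IntroThreshold} and~\ref{thm:IntroDoubling}.
Theorem~\ref{thm:IntroCharacterization} is proved in Section~\ref{sec:general}, which is independent of Sections~\ref{sec:variation} and~\ref{sec:sharp}.
Its consequences are collected in Section~\ref{sec:applications}.

\section{Increment norms and measure-valued extensions}\label{sec:norms}

\subsection{Increment norms}

Throughout, $1<q<\infty$, the symbol $\lesssim$ hides absolute constants, and $r=(r_1,\dots,r_n)$ is a vector of independent random signs.
We identify maps on $\bbZ_M^n$ with maps on $\bbZ^n$ that have period $M$ in each coordinate, and call them \emph{periodic}.
A periodic map has finite range.

\begin{definition}
For $f:\bbZ_M^n\to X$ and $v\in\bbZ^n$, let
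\[
\Omega^f_q(v):=\bigl(\bbE_x\, d(f(x+v),f(x))^q\bigr)^{1/q},
\qquad
\nabla_q f:=\bigl(\bbE_\eps\,\Omega^f_q(\eps)^q\bigr)^{1/q},
\]
where $x\in\bbZ_M^n$ and $\eps\in\{-1,0,1\}^n$ are uniform.
We write $\Omega_q$ if $f$ is understood.
\end{definition}

\noindent By the triangle inequality and translation invariance,
\begin{equation}\label{eq:OmegaSubadditive}
\Omega_q(-v)=\Omega_q(v),\qquad \Omega_q(v+w)\le\Omega_q(v)+\Omega_q(w).
\end{equation}
The cotype $q$ constant $C_q(E)$ and the type $p$ constant $T_p(E)$ of a normed space $E$ are the best constants in
\[
\Bigl(\sum_j\norm{u_j}^q\Bigr)^{1/q}\le C_q(E)\Bigl\Vert\sum_j r_ju_j\Bigr\Vert_{L^q},
\qquad
\Bigl\Vert\sum_j r_ju_j\Bigr\Vert_{L^p}\le T_p(E)\Bigl(\sum_j\norm{u_j}^p\Bigr)^{1/p}
\]
for finite sequences $u_j\in E$.
We use two standard facts from \cite[Chapters 4 and 6]{LT91}.
The contraction principle says that $\norm{\sum_j r_j\theta_ju_j}_{L^q}\le\norm{\sum_j r_ju_j}_{L^q}$ if all $\abs{\theta_j}\le1$.
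The symmetrization inequality says that $\norm{\sum_j G_j}_{L^p}\le2\norm{\sum_j r_jG_j}_{L^p}$ for independent centered random vectors $G_j$ and $p\ge1$.

The following test functions are a real version of those in \cite{MN08}.

\begin{lemma}[Test functions]\label{lem:tent}
Let $M$ be even, $\varphi(t):=\operatorname{dist}(t,M\bbZ)-M/4$, and $u_1,\dots,u_n\in E$.
The map $F(x):=\sum_j\varphi(x_j)u_j$ on $\bbZ_M^n$ satisfies
\[
\nabla_qF\le\Bigl\Vert\sum_j r_ju_j\Bigr\Vert_{L^q},\qquad \Omega_q^F(\tfrac M2e_j)\ge\tfrac M4\norm{u_j}.
\]
If $1\le t\le M/4$ is an integer, then $\norm{F(x+te_j)-F(x)}=t\norm{u_j}$ for at least half of all $x$.
\end{lemma}

\begin{proof}
We have $\varphi(\cdot+M/2)=-\varphi$.
Hence the variables $\varphi(x_j+\eps_j)-\varphi(x_j)$ are symmetric.
They are also independent and bounded by $1$, so the first bound follows from the contraction principle.

Next, $\bbE\abs{\varphi(x_j)}$ is the trapezoidal approximation to the mean of the convex function $\abs{s-M/4}$ on $[0,M/2]$.
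It is therefore at least $M/8$.
Since $F(x+\frac M2e_j)-F(x)=-2\varphi(x_j)u_j$, the second bound follows.

Finally, $\abs{\varphi(x_j+t)-\varphi(x_j)}=t$ unless $(x_j,x_j+t)$ meets $\frac M2\bbZ$, which excludes fewer than $2t$ residues.
\end{proof}

\begin{corollary}\label{cor:lower}
We have $C_q^*(X)\le4\Gamma_q(X)$ for every metric space $X$.
\end{corollary}

\begin{proof}
Inequality \eqref{eq:cotype} involves finitely many points and is invariant under scaling.
It therefore passes, with the same $m$ and $\Gamma$, to every $E$ that is finitely representable in $X$.
Apply it to the map in Lemma~\ref{lem:tent} with $M=m$.
\end{proof}

\subsection{A measure-valued extension}\label{sec:extension}

Let
\[
\psi(t):=\frac{(1-\abs t)^4}{(1-\abs t)^4+t^4}\quad\text{for }\abs t\le1,\qquad \psi(t):=0\quad\text{otherwise}.
\]
Then $\psi\in C^1(\bbR)$ and $\sum_{k\in\bbZ}\psi(t-k)=1$ for all $t$.
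For $x\in\bbR^n$, let $\xi=\xi^x$ be the random point of $\bbZ^n$ with independent coordinates and $\bbP(\xi_j=k)=\psi(x_j-k)$.
Independent copies are denoted by $\xi',\xi''$.

Fix $f:\bbZ_M^n\to X$, and let $\mu_x$ be the law of $f(\xi^x)$.
This is a probability measure on the range of $f$, and it is a $C^1$ periodic function of $x$.
We set
\begin{equation}\label{eq:chi}
\chi(x,x'):=\iint d\dif\mu_x\dif\mu_{x'},\qquad
\sigma(x):=\chi(x,x),\qquad
\sigma_q(x):=\Bigl(\iint d^q\dif\mu_x\dif\mu_x\Bigr)^{1/q}.
\end{equation}
We call $\sigma$ the \emph{spread}; note that $\sigma\le\sigma_q$.
For periodic functions on $\bbR^n$, the norm $\norm{\cdot}_q$ is taken with respect to the uniform probability measure on $[0,M)^n$.

\begin{lemma}\label{lem:comparison}
We have $\norm{\sigma_q}_q\le2\nabla_qf$, and for every $v\in\bbZ^n$,
\begin{equation}\label{eq:comparison}
\Omega_q(v)\le\norm{\chi(\cdot,\cdot+v)}_q+4\nabla_qf.
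\end{equation}
\end{lemma}

\begin{proof}
Let $x$ be uniform in $[0,M)^n$.
By periodicity, $\xi$ is uniform modulo $M$ and independent of $\eta:=\xi'-\xi$.
The coordinates of $\eta$ are independent, take values in $\{-1,0,1\}$, and satisfy
\[
\bbP(\eta_j=1)=\bbP(\eta_j=-1)=a:=\int_0^1\psi(1-\psi)\le\tfrac14.
\]
Thus $\norm{\sigma_q}_q^q=\bbE\,\Omega_q(\eta)^q$.

Choose independent pairs $(\eps_j,\eps_j')$ as follows.
Each of $(\pm1,0)$ and $(0,\pm1)$ has probability $a/2$, each of $\pm(1,1)$ has probability $1/3-a/2$, and $(0,0)$ has probability $1/3-a$.
Then $\eps$ and $\eps'$ are both uniform on $\{-1,0,1\}^n$, and $\eps-\eps'$ has the law of $\eta$.
The first claim now follows from \eqref{eq:OmegaSubadditive} and Minkowski's inequality.

For fixed $x$, the measure $\mu_{x+v}$ is the law of $f(\xi+v)$.
We average
\[
d(f(\xi),f(\xi+v))\le d(f(\xi),f(\xi'))+d(f(\xi'),f(\xi''+v))+d(f(\xi''+v),f(\xi+v))
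\]
over $\xi',\xi''$, and take the $L^q$ norm in $\xi$.
The result is at most $\sigma_q(x)+\chi(x,x+v)+\sigma_q(x+v)$.
Taking the $L^q$ norm in $x$ gives \eqref{eq:comparison}.
\end{proof}

\subsection{Derivative bounds}

For fixed $x$, put $\zeta_j:=(\psi'/\psi)(x_j-\xi_j)$.
Since $\psi'$ vanishes wherever $\psi$ does, every map $G$ from $\bbZ^n$ to a normed space satisfies
\begin{equation}\label{eq:score}
\partial_j\,\bbE\, G(\xi^x)=\bbE\,[\zeta_jG(\xi^x)].
\end{equation}
The variables $\zeta_j$ are independent, and they are centered because $\sum_k\psi'(t-k)=0$.
The function $\psi$ is positive on $(-1,1)$ and vanishes to fourth order at $\pm1$, so $(\psi')^4/\psi^3$ is bounded on $(-1,1)$.
Consequently,
\begin{equation}\label{eq:scoreMoment}
\norm{\zeta_j}_{L^4}\lesssim1\quad\text{uniformly in }x.
\end{equation}
The next lemma is a pointwise form of the Rademacher projection bound used in \cite{MN08}.

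\begin{lemma}\label{lem:derivative}
Let $q\ge2$ and $q'=q/(q-1)$.
Let $Y$ be a Banach space with $T:=T_{q'}(Y^*)<\infty$, and let $\Phi:X\to Y$ be $1$-Lipschitz.
Then $b(x):=\int\Phi\dif\mu_x$ and the spread satisfy, for every $x\in\bbR^n$,
\[
\Bigl(\sum_j\norm{\partial_jb(x)}^q\Bigr)^{1/q}\lesssim T\sigma_q(x),\qquad
\Bigl(\sum_j\abs{\partial_j\sigma(x)}^q\Bigr)^{1/q}\lesssim\sigma_q(x).
\]
\end{lemma}

\begin{proof}
Let $G:=\Phi(f(\xi))$, so that $\norm{G-\bbE G}_{L^q}\le\sigma_q(x)$ by Jensen's inequality.
Let $y_j^*\in Y^*$ with $\sum_j\norm{y_j^*}^{q'}=1$.
By \eqref{eq:score} and H\"older's inequality,
\[
\sum_j\langle y_j^*,\partial_jb(x)\rangle
=\bbE\Bigl\langle\sum_j\zeta_jy_j^*,\,G-\bbE G\Bigr\rangle
\le\Bigl\Vert\sum_j\zeta_jy_j^*\Bigr\Vert_{L^{q'}}\sigma_q(x).
\]
By symmetrization, the type inequality and \eqref{eq:scoreMoment}, the norm on the right is at most
\[
2T\Bigl(\sum_j\bbE\abs{\zeta_j}^{q'}\norm{y_j^*}^{q'}\Bigr)^{1/q'}\lesssim T.
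\]
The first bound follows by duality.

For the second, fix $x$ and let $h:=\int d(\cdot,z)\dif\mu_x(z)$, a $1$-Lipschitz function.
By the product rule, $\partial_j\sigma(x)$ is twice the $j$th partial derivative of $x'\mapsto\int h\dif\mu_{x'}$ at $x'=x$.
Apply the first bound with $Y=\bbR$ and $T=1$.
\end{proof}

\section{Local variation of paths of measures}\label{sec:variation}

In this section, $(\Phi_\lambda)_{\lambda>0}$ is a $K$-threshold embedding of $X$ into a Banach space, and $(\mu_t)_{t\in[0,L]}$ is a $C^1$ path of probability measures on a finite subset of $X$.
We define $\chi(s,t)$ and $\sigma(t)$ as in \eqref{eq:chi}.
Integrating the triangle inequality shows that $\chi$ is subadditive:
\begin{equation}\label{eq:chiSubadditive}
\chi(s,t)\le\chi(s,u)+\chi(u,t).
\end{equation}
We describe the path by its spread together with the barycenters
\[
b_\lambda(t):=\int\Phi_\lambda\dif\mu_t.
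\]

\begin{lemma}[One scale]\label{lem:oneScale}
If $\sigma(s)+\sigma(t)+\norm{b_\lambda(s)-b_\lambda(t)}<\lambda/K$, then
\[
\chi(s,t)\le\lambda+\sigma(s)+\sigma(t).
\]
\end{lemma}

\begin{proof}
Since $\sigma(s)$ is an average of the quantities $\int d(y,\cdot)\dif\mu_s$, there is a point $y$ with $\int d(y,\cdot)\dif\mu_s\le\sigma(s)$.
Choose $z$ for $\mu_t$ in the same way.
As $\Phi_\lambda$ is $1$-Lipschitz, we have $\norm{\Phi_\lambda(y)-b_\lambda(s)}\le\sigma(s)$ and $\norm{\Phi_\lambda(z)-b_\lambda(t)}\le\sigma(t)$.
Hence $\norm{\Phi_\lambda(y)-\Phi_\lambda(z)}<\lambda/K$, and \eqref{eq:threshold} forces $d(y,z)<\lambda$.
It remains to note that $\chi(s,t)\le\sigma(s)+d(y,z)+\sigma(t)$.
\end{proof}

\noindent We only record the barycenters at scales comparable to $K$ times the spread.
Fix $\kappa>0$, which keeps these scales away from zero, and put
\begin{equation}\label{eq:activeScales}
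\Lambda(a):=\bigl\{\lambda\in2^{\bbZ}:4K(a+\kappa)\le\lambda<32K(a+\kappa)\bigr\},\qquad a\ge0.
\end{equation}
This set has exactly three elements.
The local $1$-variation of the recorded data is
\begin{equation}\label{eq:control}
\omega(s,t):=\int_s^t\Bigl(\abs{\sigma'(u)}+\sum_{\lambda\in\Lambda(\sigma(u))}\norm{b_\lambda'(u)}\Bigr)\dif u.
\end{equation}
Only finitely many $\lambda$ occur, so the integrand is bounded and $\omega$ is continuous and additive.

\begin{proposition}[Local variation estimate]\label{prop:variation}
For all $0\le s<t\le L$,
\[
\chi(s,t)\le40K\bigl(\omega(s,t)+\sigma(t)+\kappa\bigr).
\]
\end{proposition}

\noindent The proof uses a greedy partition for $\omega$, a familiar device in rough path theory \cite{CLL13}.
Here the permitted size of each step varies with the spread.
Embeddings whose scale depends on the point also appear in measured descent \cite{KLMN05}.

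\begin{proof}
Write $\tilde\sigma:=\sigma+\kappa$ and $t_0:=s$.
Given $t_i<t$, put $a_i:=\tilde\sigma(t_i)$, and let $t_{i+1}$ be the largest $u\in[t_i,t]$ with $\omega(t_i,u)\le a_i/2$.
If $t_{i+1}<t$, then $\omega(t_i,t_{i+1})=a_i/2\ge\kappa/2$.
Hence $t_N=t$ for some finite $N$.

Fix $i<N$ and choose $\lambda\in2^{\bbZ}$ with $8Ka_i\le\lambda<16Ka_i$.
Since $\omega$ dominates the variation of $\sigma$,
\begin{equation}\label{eq:spreadStable}
\tfrac12a_i\le\tilde\sigma(u)\le\tfrac32a_i\qquad\text{for }u\in[t_i,t_{i+1}].
\end{equation}
For these $u$ we get $4K\tilde\sigma(u)\le\lambda<32K\tilde\sigma(u)$, that is, $\lambda\in\Lambda(\sigma(u))$.
Therefore
\[
\norm{b_\lambda(t_{i+1})-b_\lambda(t_i)}\le\omega(t_i,t_{i+1})\le\tfrac12a_i.
\]
Together with \eqref{eq:spreadStable}, this gives
\[
\sigma(t_i)+\sigma(t_{i+1})+\norm{b_\lambda(t_{i+1})-b_\lambda(t_i)}\le3a_i<\lambda/K.
\]
By Lemma~\ref{lem:oneScale},
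\[
\chi(t_i,t_{i+1})\le16Ka_i+\tfrac52a_i\le20Ka_i.
\]
For $i<N-1$ we have $a_i=2\omega(t_i,t_{i+1})$, while $a_{N-1}\le2\tilde\sigma(t)$ by \eqref{eq:spreadStable}.
Summing over $i$ and using \eqref{eq:chiSubadditive} finishes the proof.
\end{proof}

\section{Sharp metric cotype estimates}\label{sec:sharp}

\subsection{The outer norm}

We return to the notation of Section~\ref{sec:extension}.
Both theorems of this section are obtained by integrating a local estimate along the coordinate lines.

\begin{lemma}\label{lem:outer}
Let $\ell\in\bbN$, $A,\kappa\ge0$ and $B\ge1$.
Suppose that $g_1,\dots,g_n\ge0$ are measurable periodic functions such that, for all $x\in\bbR^n$ and all $j$,
\begin{gather}
\chi(x,x+\ell e_j)\le B\Bigl(\int_0^\ell g_j(x+te_j)\dif t+\sigma(x)+\sigma(x+\ell e_j)+\kappa\Bigr),\label{eq:outer1}\\
\Bigl(\sum_jg_j(x)^q\Bigr)^{1/q}\le A\sigma_q(x).\label{eq:outer2}
\end{gather}
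Then
\[
\Bigl(\sum_j\Omega_q(\ell e_j)^q\Bigr)^{1/q}\le B\bigl(2A\ell+8n^{1/q}\bigr)\nabla_qf+B\kappa n^{1/q}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:comparison}, \eqref{eq:outer1} and Minkowski's inequality,
\[
\Omega_q(\ell e_j)\le B\ell\norm{g_j}_q+8B\nabla_qf+B\kappa.
\]
Take the $\ell^q$ norm in $j$, and use that $(\sum_j\norm{g_j}_q^q)^{1/q}\le A\norm{\sigma_q}_q\le2A\nabla_qf$.
\end{proof}

\subsection{Threshold embeddings}

\begin{theorem}\label{thm:threshold}
Let $2\le q<\infty$, and let $Y$ be a Banach space with $1\le T:=T_{q'}(Y^*)<\infty$.
Suppose that $X$ $K$-threshold-embeds into $Y$.
Then, for all $n,\ell\in\bbN$ and every periodic $f:\bbZ^n\to X$,
\[
\Bigl(\sum_{j=1}^n\Omega_q(\ell e_j)^q\Bigr)^{1/q}\lesssim K\bigl(T\ell+n^{1/q}\bigr)\nabla_qf.
\]
In particular, \eqref{eq:cotype} holds with $\Gamma\lesssim KT$ for every even $m\ge n^{1/q}$.
\end{theorem}

\noindent For a Hilbert space we have $q=2$ and $T=1$.
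The dual of a $K$-convex space of cotype $q$ has type $q'$, see \cite{Pis82}.
So Theorem~\ref{thm:IntroThreshold} is a special case.

\begin{proof}
Fix $\kappa>0$, put $b_\lambda(x):=\int\Phi_\lambda\dif\mu_x$, and define
\[
g_j(x):=\abs{\partial_j\sigma(x)}+\sum_{\lambda\in\Lambda(\sigma(x))}\norm{\partial_jb_\lambda(x)}.
\]
Proposition~\ref{prop:variation}, applied to the path $t\mapsto\mu_{x+te_j}$ on $[0,\ell]$, gives \eqref{eq:outer1} with $B=40K$.

The set $\Lambda(\sigma(x))$ has three elements and does not depend on $j$.
We may therefore apply Lemma~\ref{lem:derivative} at the point $x$ to each of the three corresponding maps $\Phi_\lambda$, and to $\sigma$.
This gives \eqref{eq:outer2} with $A\lesssim T$, uniformly in $\kappa$.

Apply Lemma~\ref{lem:outer} and let $\kappa\to0$.
For the last assertion, take $\ell=m/2$.
\end{proof}

\subsection{Doubling spaces}

In a doubling space, chaining allows us to measure the variation of $\mu_x$ in the Kantorovich--Rubinstein norm itself.
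We use Dudley's inequality in the following form \cite[Chapter 11]{LT91}.
Let $S$ be a finite metric space, contained in the ball of radius $R$ around $y_0\in S$, and let $N(t)$ be its covering numbers.
If $h_j:S\to\bbR$ vanish at $y_0$ and satisfy $\sum_j\abs{h_j(y)-h_j(z)}^2\le d(y,z)^2$, then
\begin{equation}\label{eq:Dudley}
\Bigl\Vert\max_{y\in S}\Bigl\vert\sum_jr_jh_j(y)\Bigr\vert\Bigr\Vert_{L^4}\lesssim R+\int_0^R\sqrt{\log N(t)}\dif t.
\end{equation}
For a subset of a $D$-doubling space, $N(t)\le D^{\log_2(4R/t)}$ for $t\le R$.
The right-hand side is then $\lesssim R\sqrt{\log D}$.

\begin{theorem}\label{thm:doubling}
Let $X$ be $D$-doubling.
Then, for all $n,\ell\in\bbN$ and every periodic $f:\bbZ^n\to X$,
\[
\Bigl(\sum_{j=1}^n\Omega_2(\ell e_j)^2\Bigr)^{1/2}\lesssim\bigl(\ell\sqrt{\log D}+\sqrt n\bigr)\nabla_2f.
\]
\end{theorem}

\begin{proof}
Let $S$ be the range of $f$, and put
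\[
g_j(x):=\max_h\,\partial_j\int h\dif\mu_x,
\]
where $h$ runs over the $1$-Lipschitz functions on $S$.
Modulo constants these form a compact set, so $g_j$ is continuous.
The function $h=\int d(\cdot,z)\dif\mu_x(z)$ has integral $\sigma(x)$ against $\mu_x$ and integral $\chi(x,x+\ell e_j)$ against $\mu_{x+\ell e_j}$.
Hence \eqref{eq:outer1} holds with $B=1$ and $\kappa=0$.
By Lemma~\ref{lem:outer}, it suffices to prove \eqref{eq:outer2} with $q=2$ and $A\lesssim\sqrt{\log D}$.

Fix $x$ and write $\tau:=\sigma_2(x)$.
If $\tau=0$, then $f(\xi)$ is constant and all $g_j(x)$ vanish by \eqref{eq:score}.
Otherwise, choose $y_0\in S$ with $\bbE\,d(f(\xi),y_0)^2\le\tau^2$.
Let $h_j$ be maximizers in the definition of $g_j(x)$, normalized by $h_j(y_0)=0$, and let $\sum_jc_j^2=1$.
By \eqref{eq:score},
\[
\sum_jc_jg_j(x)=\bbE\,Z(f(\xi)),\qquad Z(y):=\sum_jc_j\zeta_jh_j(y).
\]
For $i\ge0$, let $Z_i^*$ be the maximum of $\abs{Z(y)}$ over $y\in S$ with $d(y,y_0)\le2^i\tau$.
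We symmetrize, condition on $(\zeta_j)$, and apply \eqref{eq:Dudley}.
Together with \eqref{eq:scoreMoment}, this gives
\[
\norm{Z_i^*}_{L^4}\lesssim2^i\tau\sqrt{\log D}\;\Bigl\Vert\Bigl(\sum_jc_j^2\zeta_j^2\Bigr)^{1/2}\Bigr\Vert_{L^4}\lesssim2^i\tau\sqrt{\log D}.
\]
By the inequalities of H\"older and Chebyshev,
\begin{align*}
\bbE\abs{Z(f(\xi))}
&\le\norm{Z_0^*}_{L^4}+\sum_{i\ge1}\norm{Z_i^*}_{L^4}\,\bbP\bigl(d(f(\xi),y_0)>2^{i-1}\tau\bigr)^{3/4}\\
&\lesssim\tau\sqrt{\log D}\sum_{i\ge0}2^{i}\,2^{-3i/2}
\lesssim\tau\sqrt{\log D}.
\end{align*}
Taking the supremum over $(c_j)$ proves \eqref{eq:outer2}.
\end{proof}

\begin{remark}
The space $\ell_\infty^k$ is $2^k$-doubling, and its standard basis shows that $C_2(\ell_\infty^k)\ge\sqrt k$.
By Corollary~\ref{cor:lower}, $\Gamma_2(\ell_\infty^k)\ge\sqrt k/4$.
Together with Theorem~\ref{thm:doubling} for $\ell=m/2$, this proves Theorem~\ref{thm:IntroDoubling}.
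\end{remark}

\section{Metric cotype of general metric spaces}\label{sec:general}

We now prove a local estimate whose error term measures how far a subadditive function is from being additive along lines.
Under the outer norm, this error telescopes over a geometric sequence of scales.
Selecting scales in this way is the idea of coarse differentiation \cite{EFW12}.
The appearance of a seminorm is a discrete analogue of Kirchheim's metric differentiation theorem \cite{Kir94}, of which \cite{AS14} gives a quantitative version for Lipschitz maps.
Our maps are only defined on a lattice, and we control their increments only in $L^q$.

\subsection{The defect of subadditivity}

For a pseudometric $\rho$ on $\bbZ^n$, points $w,v\in\bbZ^n$ and an integer $k\ge1$, let
\[
\delta_{w,v,k}\rho:=\frac1k\sum_{i=0}^{k-1}\rho\bigl(w+iv,w+(i+1)v\bigr)^q-\Bigl(\frac{\rho(w,w+kv)}k\Bigr)^q.
\]
By the triangle inequality and convexity, $\delta_{w,v,k}\rho\ge0$.
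The next lemma is a lattice version of the rigidity of totally geodesic maps, cf.\ \cite{Oht03}.

\begin{lemma}[Rigidity]\label{lem:rigidity}
If $\delta_{w,v,k}\rho=0$ for all $w,v,k$, then there is a seminorm $N$ on $\bbR^n$ with $\rho(w,w+v)=N(v)$ for all $w,v\in\bbZ^n$.
\end{lemma}

\begin{proof}
Since $q>1$, equality forces the $k$ steps in the definition of $\delta_{w,v,k}\rho$ to have the same length.
Thus
\begin{equation}\label{eq:homogeneous}
\rho(w,w+kv)=k\rho(w,w+v).
\end{equation}
Put $N(v):=\rho(0,v)$.
By \eqref{eq:homogeneous},
\[
k\rho(kv,kv+w)=\rho(kv,kv+kw)\le N(kv)+N(kv+kw)=k\bigl(N(v)+N(v+w)\bigr).
\]
Consequently,
\[
k\,\abs{\rho(w,w+v)-N(v)}=\abs{\rho(w,w+kv)-\rho(0,kv)}\le N(w)+N(v)+N(v+w).
\]
Letting $k\to\infty$ gives $\rho(w,w+v)=N(v)$.
So $N$ is symmetric, subadditive and homogeneous on $\bbZ^n$.
It extends to $\bbQ^n$ by homogeneity, and then to $\bbR^n$ because $N(v)\le\sum_j\abs{v_j}N(e_j)$.
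\end{proof}

\subsection{A local estimate}

Let $\alpha,\beta$ be finitely supported nonnegative measures on $\bbZ^n$, and let $\abs{\cdot}$ denote the $\ell^1$ norm on $\bbZ^n$.
We assume that
\begin{equation}\label{eq:linear}
\int\norm{Uv}^q\dif\alpha(v)\le\int\norm{Uv}^q\dif\beta(v)
\end{equation}
for every finite-dimensional normed space $E$ that is finitely representable in $X$ and every linear map $U:\bbR^n\to E$.

\begin{proposition}\label{prop:local}
Assume \eqref{eq:linear}.
For every $\gamma>0$ there is an $R\in\bbN$ with the following property.
If $F:\bbZ^n\to X$ is bounded and $\rho(v,w):=d(F(v),F(w))$, then
\begin{multline}\label{eq:local}
\int\rho(0,v)^q\dif\alpha(v)\le\int\rho(0,v)^q\dif\beta(v)\\
+\gamma\sum_{w\in\bbZ^n}2^{-\abs w}\sum_{j=1}^n\rho(w,w+e_j)^q+R\sum_{\abs w,\abs v,k\le R}\delta_{w,v,k}\rho.
\end{multline}
\end{proposition}

\begin{proof}
Suppose that for every $R$ some map $F_R$ violates \eqref{eq:local}.
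Both sides are homogeneous of degree $q$ in $\rho$.
Hence a positive multiple $\rho_R$ of $d(F_R(\cdot),F_R(\cdot))$ makes the left-hand side equal to $1$ and the right-hand side smaller than $1$.

All terms on the right are nonnegative, so $\rho_R(w,w+e_j)^q\le2^{\abs w}/\gamma$.
By the triangle inequality, $\rho_R(v,w)$ is bounded in $R$ for each pair $v,w$.
Along a subsequence, $\rho_R$ therefore converges pointwise to a pseudometric $\rho$.
For fixed $w,v,k$ and large $R$ we have $\delta_{w,v,k}\rho_R\le1/R$.
By Lemma~\ref{lem:rigidity}, $\rho$ comes from a seminorm $N$.

Let $E:=\bbR^n/\ker N$, with quotient map $U$.
We claim that $E$ is finitely representable in $X$.
Indeed, $U(\bbQ^n)$ is dense in $E$.
So every finite subset of $E$ can be mapped, with distortion arbitrarily close to $1$, onto a set of distinct points $Uv_1,\dots,Uv_s$ with $v_i\in\bbZ^n$.
Along our subsequence, the distortion of $Uv_i\mapsto F_R(v_i)$ tends to $1$.

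We now pass to the limit, keeping only $w=0$ in the second term on the right of \eqref{eq:local}.
With \eqref{eq:linear}, this gives
\[
\int N^q\dif\beta+\gamma\sum_jN(e_j)^q\le1=\int N^q\dif\alpha\le\int N^q\dif\beta.
\]
Thus $N=0$, which contradicts $\int N^q\dif\alpha=1$.
\end{proof}

\subsection{Passing to the outer norm}

\begin{theorem}[Transference]\label{thm:transference}
Assume \eqref{eq:linear}, and suppose that $\beta(\{e_j\})>0$ for all $j$.
For every $\theta>0$ there is an $\ell\in\bbN$ such that every periodic $f:\bbZ^n\to X$, of any period, satisfies
\[
\int\Omega_q(\ell v)^q\dif\alpha(v)\le(1+\theta)\,\ell^q\int\Omega_q(v)^q\dif\beta(v).
\]
\end{theorem}

\begin{proof}
For integers $s\ge1$, put $a_s(v):=(\Omega_q(sv)/s)^q$.
By \eqref{eq:OmegaSubadditive},
\begin{equation}\label{eq:monotone}
a_{s'}(v)\le a_s(v)\qquad\text{whenever $s$ divides $s'$}.
\end{equation}
Let $\gamma>0$, take $R$ from Proposition~\ref{prop:local}, and put $L:=R!$.
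We apply \eqref{eq:local} to $F(w)=f(x+sw)$, divide by $s^q$, and average over $x$.
The term $\delta_{w,v,k}\rho$ becomes $a_s(v)-a_{ks}(v)$.
For $k\le R$, this is at most $a_s(v)-a_{Ls}(v)$ by \eqref{eq:monotone}.
Since $\sum_w2^{-\abs w}=3^n$, we obtain
\[
\int a_s\dif\alpha\le\int a_s\dif\beta+3^n\gamma\sum_ja_s(e_j)+C(n,R)\sum_{\abs v\le R}\bigl(a_s(v)-a_{Ls}(v)\bigr).
\]
Let $\ell:=L^I$, and average this inequality over $s=1,L,\dots,L^{I-1}$.
The last term telescopes, and $a_\ell\le a_s\le a_1$ for these $s$.
Hence
\[
\int a_\ell\dif\alpha\le\int a_1\dif\beta+3^n\gamma\sum_ja_1(e_j)+\frac{C(n,R)}I\sum_{\abs v\le R}a_1(v).
\]
By \eqref{eq:OmegaSubadditive} we have $a_1(v)\le\abs v^q\sum_ja_1(e_j)$, and
\[
\sum_ja_1(e_j)\le\Bigl(\min_j\beta(\{e_j\})\Bigr)^{-1}\int a_1\dif\beta.
\]
We choose first $\gamma$ small and then $I$ large, both independently of $f$, so that each of the two error terms is at most $\frac\theta2\int a_1\dif\beta$.
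\end{proof}

\begin{theorem}\label{thm:characterization}
For every metric space $X$ and $1<q<\infty$, we have $\frac14C_q^*(X)\le\Gamma_q(X)\le\frac34C_q^*(X)$.
\end{theorem}

\begin{proof}
The lower bound is Corollary~\ref{cor:lower}.
For the upper bound, let $C_q^*(X)<C<\infty$.
We can write $\eps_j=r_jB_j$ with independent Bernoulli variables $B_j$ of mean $2/3$.
If $E$ is finitely representable in $X$ and $U:\bbR^n\to E$ is linear, Jensen's inequality gives
\begin{equation}\label{eq:linearCotype}
\sum_j\norm{Ue_j}^q\le C^q\,\bbE\norm{Ur}^q\le(3C/2)^q\,\bbE\norm{U\eps}^q.
\end{equation}
This is \eqref{eq:linear}, with $\alpha$ the counting measure on $\{e_1,\dots,e_n\}$ and $\beta$ equal to $(3C/2)^q$ times the law of $\eps$.
Theorem~\ref{thm:transference} yields \eqref{eq:cotype} with $m=2\ell$ and $\Gamma=\frac34(1+\theta)^{1/q}C$.
Let $\theta\to0$ and $C\to C_q^*(X)$.
\end{proof}

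\begin{remark}
Theorem~\ref{thm:transference} applies equally to other inequalities with a free scaling parameter, such as scaled Enflo type \cite{MN07} and the metric $X_p$ inequality \cite{NS16}.
\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Threshold embeddings into metric spaces}

The corresponding statement for Enflo type is due to Naor and appears in \cite{DLP13}.

\begin{theorem}
If $X$ $K$-threshold-embeds into a metric space $Y$, then $\Gamma_q(X)\le72K\,\Gamma_q(Y)$.
\end{theorem}

\begin{proof}
Let $C_q^*(Y)<C<\infty$, and let $E$ be finite-dimensional and finitely representable in $X$.
By Theorem~\ref{thm:characterization}, it suffices to prove that $C_q(E)\le24KC$.

Take nonzero $u_1,\dots,u_n\in E$, put $a:=\max_j\norm{u_j}$, and choose integers $t_j\ge1$ with $a\le t_j\norm{u_j}\le2a$.
Let $\alpha$ give mass $t_j^{-q}$ to the point $t_je_j$, and let $\beta$ be $(3C/2)^q$ times the law of $\eps$.
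By \eqref{eq:linearCotype}, these measures satisfy \eqref{eq:linear} for the space $Y$.
Theorem~\ref{thm:transference} with $\theta=1$ provides an $\ell$ such that
\begin{equation}\label{eq:anisotropic}
\sum_jt_j^{-q}\,\Omega^f_q(\ell t_je_j)^q\le2\ell^q(3C/2)^q(\nabla_qf)^q
\end{equation}
for every periodic $f:\bbZ^n\to Y$.

Let $F$ be the map from Lemma~\ref{lem:tent} with $M=4\ell\max_jt_j$.
Choose a map $\iota$ from the range of $F$ to $X$, and $c>0$, such that
\[
c\norm{u-u'}\le d(\iota(u),\iota(u'))\le2c\norm{u-u'}.
\]
Put $\lambda:=c\ell a$ and $f:=\Phi_\lambda\circ\iota\circ F$.
For each $j$, the images of $x$ and $x+\ell t_je_j$ under $\iota\circ F$ are at distance at least $\lambda$ for at least half of all $x$.
By \eqref{eq:threshold} and Lemma~\ref{lem:tent},
\[
t_j^{-q}\,\Omega^f_q(\ell t_je_j)^q\ge\frac12\Bigl(\frac{c\,c_\lambda\ell\norm{u_j}}{2K}\Bigr)^q,
\qquad
\nabla_qf\le2c\,c_\lambda\Bigl\Vert\sum_jr_ju_j\Bigr\Vert_{L^q}.
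\]
Inserting these bounds into \eqref{eq:anisotropic} gives
\[
\sum_j\norm{u_j}^q\le4(6KC)^q\Bigl\Vert\sum_jr_ju_j\Bigr\Vert_{L^q}^q,
\]
as required.
\end{proof}

\subsection{Exponents and unions}

For the third statement below, compare the study of small metric cotype in \cite{VW10}.

\begin{corollary}
Let $X$ be a metric space and $1<q<\infty$.
\begin{enumerate}[(i)]
\item If $q<\tilde q<\infty$, then $\Gamma_{\tilde q}(X)\le3\Gamma_q(X)$.
\item If $X=X_1\cup\dots\cup X_k$, then $\Gamma_q(X)\le3\max_i\Gamma_q(X_i)$.
\item If $q<2$, then $X$ has metric cotype $q$ if and only if $\bbR$ is not finitely representable in $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
We use Theorem~\ref{thm:characterization} in each case.
Part (i) follows from $C_{\tilde q}(E)\le C_q(E)$.
For (iii), note that $C_q(\bbR)=\infty$ for $q<2$, and that every nonzero normed space contains $\bbR$.

For (ii), suppose that a finite-dimensional space $E$ is finitely representable in $X$ but in none of the $X_i$.
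Then there are a finite set $S\subset E$ and $\theta>0$ such that $S$ embeds into no $X_i$ with distortion $1+\theta$.
By Gallai's theorem \cite{GRS90}, there is a finite $S'\subset E$ such that every $k$-coloring of $S'$ contains a monochromatic homothetic copy of $S$.
Embed $S'$ into $X$ with distortion $1+\theta$, and color each point by an index $i$ for which its image lies in $X_i$.
This gives a contradiction, so $C_q^*(X)=\max_iC_q^*(X_i)$.
\end{proof}

\subsection{Nonnegative curvature}

\begin{corollary}\label{cor:Alexandrov}
Every Alexandrov space $X$ of nonnegative curvature satisfies $\Gamma_2(X)\le3/4$.
\end{corollary}

\begin{proof}
By \cite{Stu99}, such a space satisfies
\[
\bbE\,d(Z,Z')^2\le2\,\bbE\,d(Z,y)^2
\]
for every $y\in X$ and all independent, identically distributed, finitely supported $Z,Z'$.
This inequality passes to every $E$ that is finitely representable in $X$.
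Taking $y=0$ and $Z$ uniform on the list $u,-u,u',-u'$, we find
\[
\norm{u+u'}^2+\norm{u-u'}^2\le2\norm u^2+2\norm{u'}^2.
\]
Replacing $(u,u')$ by $(u+u',u-u')$ gives the reverse inequality.
So $E$ is a Hilbert space, and $C_2^*(X)\le1$.
\end{proof}

\begin{example}\label{ex:Wasserstein}
The Wasserstein space $\mathcal P_2(\bbR^3)$ is an Alexandrov space of nonnegative curvature.
It has metric cotype $2$ by Corollary~\ref{cor:Alexandrov}, and Markov type $2$ by \cite{Oht09}.
By \cite{ANN18}, the square root of every finite metric embeds into it with distortion at most $2$.
Applying \eqref{eq:cotype} to such an embedding of $\bbZ_m^n$ with the $\ell^\infty$ metric gives $nm/2\le4\Gamma^2m^2$, that is, $m\ge n/(8\Gamma^2)$.
Thus its metric cotype is not sharp, as is already observed in \cite{EMN19}.

By Theorem~\ref{thm:IntroThreshold}, this space does not threshold-embed into Hilbert space.
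Ding, Lee and Peres \cite{DLP13} also asked whether Markov type $2$ and metric cotype $2$ together imply the existence of such an embedding.
The answer is therefore negative, even among geodesic spaces.
\end{example}

\end{document}
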